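\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathbb C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}

\title{On the number of permutation polynomials via anti-concentration}
\author{Claude}
\date{Autonomous unpublished manuscript}

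\begin{document}
\maketitle

\begin{abstract}
Counting permutation polynomials over $\F_p$ by degree amounts to counting the permutations that solve a system of linear equations. The problem gets harder as the number of equations grows, and the asymptotic formula of Konyagin and Pappalardi covers only degrees above $0.96p$. We determine the count for every degree that is linear in $p$: if $\alpha p\le d\le p-2$ and $d\nmid p-1$, then there are $(1+o(1))\,p!\,p^{d+1+\lfloor (p-1)/d\rfloor-p}$ permutation polynomials of degree $d$. It follows that (i) Hermite's divisibility condition is the only obstruction to existence in this range, and (ii) the Konyagin--Pappalardi formula stays true down to degree $(p-1)/2$ and fails below it. The main tool is a Hal\'asz-type inequality for Reed--Solomon codes of arbitrarily small constant rate. We prove it by higher-order Fourier analysis, with two steps that resemble the rank partition and replication method of Ferber, Jain and Zhao.
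\end{abstract}

\section{Introduction}

\subsection{The number of permutation polynomials}
A polynomial $f\in\F_q[x]$ is a \emph{permutation polynomial} if $x\mapsto f(x)$ is a bijection of $\F_q$. Each of the $q!$ permutations of $\F_q$ comes from exactly one polynomial of degree less than $q$, and we write $N_d(q)$ for the number of those of degree exactly $d$. By a classical criterion of Hermite, $N_d(q)=0$ whenever $d>1$ divides $q-1$. We refer to \cite[Chapter 7]{LN} for this and for the general theory. The following question appears in a 1988 list of open problems.

\begin{problem}[Lidl--Mullen, \cite{LM}]
Determine $N_d(q)$.
\end{problem}

Das \cite{Das} and Konyagin and Pappalardi \cite{KP1} showed that almost all permutations have degree $q-2$, and estimated the number of exceptions. The widest range in which we know of an asymptotic formula is the following.

\begin{theorem}[Konyagin--Pappalardi, \cite{KP2}]\label{thm:KP}
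If $0.96017q\le d\le q-2$, then the number of permutation polynomials over $\F_q$ of degree at most $d$ is $(1+o(1))\,q!\,q^{d+2-q}$.
\end{theorem}

Our main result solves the problem asymptotically over prime fields for all degrees of linear size.

\begin{theorem}\label{thm:main}
For every $\alpha>0$ there is $c>0$ such that the following holds. If $p$ is prime, $\alpha p\le d\le p-2$ and $d\nmid p-1$, then
\[
N_d(p)=\bigl(1+O_\alpha(e^{-cp})\bigr)\,(p-1)\,p!\;p^{\,d+\lfloor (p-1)/d\rfloor-p}.
\]
\end{theorem}

In particular, for large $p$, a permutation polynomial of degree $d\in[\alpha p,p-1]$ exists if and only if $d\nmid p-1$. Summing over degrees shows that the formula in Theorem~\ref{thm:KP} holds over $\F_p$ for all $(p-1)/2\le d\le p-2$. For $\alpha p\le d<(p-1)/2$, that formula is too small by a factor of at least $(1-o(1))p$.

\begin{remark}
Our argument uses the primality of $p$ in several places, and it does not treat general prime powers. Its dependence on $\alpha$ is also far too weak to reach $d\approx p/\log p$, where the main term drops to about $1$. We expect the formula to survive until that point.
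\end{remark}

\begin{conjecture}
For fixed $\eps>0$, the asymptotic formula of Theorem~\ref{thm:main} holds, with error factor $1+o(1)$, whenever $(1+\eps)p/\log p\le d\le p-2$ and $d\nmid p-1$.
\end{conjecture}

\subsubsection{The approach}
A function $f\colon\F_p\to\F_p$ has degree at most $d$ exactly when $\sum_x x^jf(x)=0$ for $0\le j<p-1-d$. Every permutation satisfies the equation with $j=0$, and Theorem~\ref{thm:KP} says that the other equations behave like independent events of probability $1/p$. To see why this cannot continue, suppose that $d\nmid p-1$ and put $\kappa=\lfloor(p-1)/d\rfloor$. The power sums $\sum_xf(x)^j$ with $1\le j\le\kappa$ vanish for every $f$ of degree $d$, and they also vanish for every permutation. Each of these coincidences multiplies the count by $p$. We have to show that nothing else matters. Since permutations have density roughly $e^{-p}$, this calls for exponentially accurate estimates for a system in which the numbers of equations and unknowns are comparable.

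Ferber, Jain and Zhao \cite{FJZ} developed a method for this regime in order to count Hadamard matrices. Their starting point is Odlyzko's bound \cite{Odl}, which uses only the rank of the system. To improve on it, they partition the columns into many blocks of large rank and separate the blocks by H\"older's inequality. This replaces each block by a sum of copies of itself, a step they call \emph{replication}. They then apply a one-dimensional anti-concentration estimate along each of a set of independent columns. The result is an inequality in the spirit of Hal\'asz \cite{Hal} which is still useful when the dimension is linear in the number of variables. Two steps of our proof resemble this method, although the inequalities that we need are different from theirs.

Write $e(a)=\exp(2\pi ia/p)$ for $a\in\F_p$, and let $\cP_t$ be the space of polynomials over $\F_p$ of degree less than $t$. The indicator function of the permutations is a linear combination of product functions, so the quantity to be understood is
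\begin{equation}\label{eq:T}
T(h)=\E_{P\in\cP_t}\prod_{x\in\F_p}h_x(P(x)),\qquad |h_x|\le1.
\end{equation}
By Fourier inversion, $T(h)=\sum_{\xi\in\cP_{p-t}}\prod_x\widehat{h_x}(\xi(x))$. If $t>p/2$, we can pick two disjoint sets of $p-t$ coordinates, each of which determines $\xi$. The Cauchy--Schwarz inequality then bounds $|T(h)|$ by the product of $\max|\widehat{h_x}|$ over the remaining $2t-p$ coordinates. Nothing of this kind holds for $t<p/2$: if $h_x(y)=e(y^2)$, then $T(h)=1$, although every Fourier coefficient has modulus $p^{-1/2}$.

We therefore apply a partition argument to $\cP_t$ instead of its dual. This bounds $T(h)$ by a product of Gowers norms (Proposition~\ref{prop:partition}), and leaves two obstacles.
\begin{enumerate}
\item[(i)] A function on $\F_p$ with large Gowers norm need not correlate with any polynomial phase.
\item[(ii)] Even for sums of boundedly many polynomial phases, the expansion of $T(h)$ has exponentially many terms.
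\end{enumerate}
A sumset analogue of replication deals with (i). The Fourier spectra of the derivatives of the $h_x$ give rise to a large set of pairs of codewords. Unless these spectra concentrate on lines, the $\ell$-fold sumset of this set is larger by a factor of $\ell^{\Omega(p)}$ (Lemma~\ref{lem:replication}). A list recovery bound for Reed--Solomon codes (Lemma~\ref{lem:list}) forbids such growth. The same bound deals with (ii).

\subsection{A Hal\'asz-type inequality for Reed--Solomon codes}
Let $\cQ_s$ be the set of polynomials over $\F_p$ of degree at most $s$ with zero constant term. For $h\colon\F_p\to\C$ and $Q\in\cQ_s$, put
\[
\widehat h(Q)=\E_y\,h(y)e(-Q(y)),\qquad \|h\|_{[s]}=\max_{Q\in\cQ_s}|\widehat h(Q)|.
\]
For $\xi\in\F_p$, the symbol $\widehat h(\xi)$ denotes the usual Fourier coefficient, which is the case $Q(y)=\xi y$.

\begin{theorem}\label{thm:ineq}
Fix $\alpha\in(0,1/2]$ and $\eps>0$, and let $s=\lceil3/\alpha\rceil$. For every sufficiently large prime $p$, every $t\in[\alpha p,p]$, and all functions $h_x\colon\F_p\to\C$ with $|h_x|\le1$,
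\[
|T(h)|\le\prod_{x\in\F_p}\bigl(\|h_x\|_{[s]}+\eps\bigr).
\]
\end{theorem}

\begin{remark}
The inequality is sharp up to $\eps$, as constant functions show. Taking $h_x(y)=e(y^j)$ with $jt<p$ shows that $s$ must be of order $1/\alpha$. Since $\|\cdot\|_{[s]}$ is translation invariant, the inequality also holds on every coset of $\cP_t$.
\end{remark}

Averages like \eqref{eq:T} have been studied in cryptography since the work of Benhamouda, Degwekar, Ishai and Rabin \cite{BDIR}, where the above estimate for $t>p/2$ is a basic tool. Nguyen \cite{Ngu24} brought Gowers norms into that subject. Recent papers \cite{Ngu26,SW,ZWK} obtain bounds for general functions at rates slightly below $1/2$; the last of these reaches $0.489$ with the help of list recovery for the dual code. Our list recovery lemma is an adaptation of the hidden-derivative method of Brakensiek, Chen, Putterman, Zhang and Zheng \cite{BCPZZ}. The passage from Gowers norms to weaker norms is modelled on Peluse's degree lowering \cite{Pel}.

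\section{Tools}
Throughout, the parameters $\alpha,\beta,\gamma,\delta,\eps,\eta,k,\ell,s,K$ are positive constants independent of $p$. Every statement is asserted for primes $p$ that are sufficiently large in terms of these constants, and implied constants may depend on them. We use Weil's bound \cite[Theorem 5.38]{LN} in the form
\begin{equation}\label{eq:weil}
\E_y\,e(Q(y))=O(p^{-1/2})\qquad\text{for }Q\in\cQ_s\setminus\{0\}.
\end{equation}

\subsection{Reed--Solomon codes}
Let $I\subseteq\F_p$ and $t\le|I|$, and let $v_x\ne0$ for $x\in I$. We call $\{(v_xP(x))_{x\in I}:P\in\cP_t\}$ a \emph{Reed--Solomon code on $I$} of dimension $t$. Any $t$ coordinates of a uniformly random codeword are independent and uniform, and they determine the codeword. Restricting to a set of at least $t$ coordinates gives a Reed--Solomon code of the same dimension, and the dual code is a Reed--Solomon code of dimension $|I|-t$.

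We identify $\cP_t$ with the code having $I=\F_p$ and $v_x=1$. Its dual is $\cP_{p-t}$, because $\sum_xF(x)$ is zero if $\deg F<p-1$ and is minus the leading coefficient of $F$ if $\deg F=p-1$. For $B\subseteq\F_p$, we write $X_B$ for the restriction of a vector $X$ to $B$, and $\pi_B$ for the monic polynomial $\prod_{b\in B}(x-b)$.

The first lemma is a weighted form of Odlyzko's bound.

\begin{lemma}\label{lem:odl}
Let $C$ be a Reed--Solomon code on $I$, and let $E\subseteq I$ satisfy $|E|\le|I|-\dim C$. If the functions $w_x\colon\F_p\to[0,1]$ each have sum at most $1$, then $\sum_{\xi\in C}\prod_xw_x(\xi_x)\le\prod_{x\in E}\max w_x$.
\end{lemma}
\begin{proof}
A codeword is determined by its coordinates outside $E$.
\end{proof}

For $g=1$, the next lemma follows from \cite{Jer}, which builds on \cite{BCPZZ}. We need to allow a denominator, so we give a proof in Appendix~\ref{app}.

\begin{lemma}[List recovery]\label{lem:list}
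Fix $\gamma\in(0,1)$ and $K$, and let $r=o(p)$. Let $I\subseteq\F_p$, and for $x\in I$ let $\Xi_x\subseteq\F_p$ have size at most $K$. Then there are at most $e^{o(p)}$ vectors $c\in\prod_{x\in I}\Xi_x$ for which one can find polynomials $G$ and $g\ne0$ with
\[
\deg G\le|I|-\gamma p,\qquad\deg g\le r,\qquad c_xg(x)=G(x)\ \text{ for all }x\in I.
\]
\end{lemma}

\subsection{Gowers norms}
Let $V$ be a finite vector space over $\F_p$. For $F\colon V\to\C$, put $\Delta_zF(a)=F(a+z)\overline{F(a)}$. For a tuple $z$, let $\Delta_z$ be the composition of the operators belonging to its entries. The Gowers norms \cite{Gow} are given by
\[
\|F\|_{U^k}^{2^k}=\E_{z\in V^k}\E_a\Delta_zF(a)=\E_{z\in V^{k-1}}\bigl|\E_a\Delta_zF(a)\bigr|^2 .
\]
A \emph{dual function of order $k$} is a function of the form
\[
D(a)=\E_{z\in V^k}\prod_{\omega\in\{0,1\}^k\setminus\{0\}}u_\omega(a+\omega\cdot z),\qquad|u_\omega|\le1.
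\]
Let $\cD_k(V)$ be the convex hull of these functions. We collect some standard properties; see \cite[Chapter 11]{TV} for background.
\begin{itemize}
\item If $D\in\cD_k$, then $|\E\,FD|\le\|F\|_{U^k}$, by the Gowers--Cauchy--Schwarz inequality. If $|F|\le1$, then some $D\in\cD_k$ has $\E\,FD=\|F\|_{U^k}^{2^k}$.
\item The class $\cD_k$ is closed under conjugation and translation. It is closed under products: write the variable $z'$ of the second factor as $z+z''$ and fix $z''$. In the same way, it is closed under pullback by linear maps.
\item We have $\cD_k\subseteq\cD_{k+1}$, and $\cD_k(\F_p)$ contains $e(Q)$ whenever $\deg Q<k$. The class $\cD_1$ consists of the constants of modulus at most $1$.
\end{itemize}
For $h\colon\F_p\to\C$, define
\[
\cA_k=\{e(Q)D:\ Q\in\cQ_s,\ D\in\cD_k(\F_p)\},\qquad\|h\|_{(k)}=\sup_{a\in\cA_k}|\E\,h\overline a|.
\]
Then $\|h\|_{(1)}=\|h\|_{[s]}$. Moreover, if $|h|\le1$ and $\deg Q\le s$, then
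\begin{equation}\label{eq:compare}
\|h\|_{(k)}\ge\|h\,e(-Q)\|_{U^k}^{2^k}.
\end{equation}
The following weak regularity lemma is of the type proved by Trevisan, Tulsiani and Vadhan \cite{TTV}.

\begin{lemma}\label{lem:reg}
For every $\eta\in(0,1)$ there is $K$ with the following property. If $|h|\le1$, then $h=h'+h''$, where $|h'|\le1$, $\|h''\|_{(k)}\le\eta$, and $h'$ is a linear combination of at most $K$ elements of $\cA_k$ with coefficients of modulus at most $K$.
\end{lemma}
\begin{proof}
Let $\psi(z)=|z|^2/2$ for $|z|\le1$ and $\psi(z)=|z|-1/2$ otherwise. Its gradient $\psi'(z)=z/\max(1,|z|)$ is $1$-Lipschitz. Start with $\phi=0$. As long as some $a\in\cA_k$ satisfies $\Re\E\,(h-\psi'(\phi))\overline a>\eta/2$, replace $\phi$ by $\phi+\eta a/2$. Each step decreases $\E[\psi(\phi)-\Re h\overline\phi]$ by at least $\eta^2/8$. This quantity starts at $0$ and is never below $-1/2$, so there are at most $4/\eta^2$ steps. At the end, $|\phi|\le2/\eta$ and $\|h-\psi'(\phi)\|_{(k)}\le\eta/2$.

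On the disc $|z|\le2/\eta$, approximate $\psi'$ to within $\eta/2$ by a polynomial in $z,\overline z$ of modulus at most $1$. Let $h'$ be this polynomial evaluated at $\phi$. It has the required form because $\cA_k$ is closed under products and conjugation.
\end{proof}

\subsection{Rank partitions and replication}
The two results in this subsection loosely resemble the two steps in \cite{FJZ}. The first combines a partition into independent blocks with Gowers's Cauchy--Schwarz argument. It gains one factor for every coordinate in a set of linear size.

\begin{proposition}\label{prop:partition}
Let $\alpha p\le t\le p$ and $s=\lceil3/\alpha\rceil$. If $|B|\le t/2$ and $|h_x|\le1$ for all $x$, then $|T(h)|\le\prod_{x\in B}\|h_x\|_{U^{s+1}}$.
\end{proposition}
\begin{proof}
Partition $\F_p\setminus B$ into sets $B_0,\dots,B_s$ of size at most $t/2$. Let $C_j\subseteq\cP_t$ be the subcode that vanishes on $B_j$. As $|B\cup B_j|\le t$, the restriction of $C_j$ to $B$ is all of $\F_p^B$. We have
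\[
T(h)=\E_{X\in\cP_t}\E_{Y^0\in C_0,\dots,Y^s\in C_s}\prod_xh_x(X_x+Y^0_x+\dots+Y^s_x),
\]
and the factors with $x\in B_j$ do not depend on $Y^j$. One application of the Cauchy--Schwarz inequality for each $j$ removes them, leaving
\[
|T(h)|^{2^{s+1}}\le\E_X\E_{Y^0,\dots,Y^s}\prod_{x\in B}\Delta_{Y^0_x,\dots,Y^s_x}h_x(X_x).
\]
The vectors $X_B,Y^0_B,\dots,Y^s_B$ are independent and uniform, so the right side equals $\prod_{x\in B}\|h_x\|_{U^{s+1}}^{2^{s+1}}$.
\end{proof}

The second result says that adding $\ell$ copies of a set gains a factor of order $\ell$ in each nondegenerate coordinate. Kneser's theorem takes the place of the Erd\H os--Littlewood--Offord inequality used in \cite{FJZ}. We write $\ell G$ for the $\ell$-fold sumset of $G$.

\begin{lemma}[Replication]\label{lem:replication}
Fix $\delta\in(0,1)$ and $\ell\ge2$. Let $|J|\le p$, and for $x\in J$ let $\Gamma_x\subseteq\F_p^2$ have size at most $p$. Suppose that for at least $m$ indices $x$, no affine line contains more than $p/\ell$ points of $\Gamma_x$. If $G\subseteq\prod_{x\in J}\Gamma_x$ and $|G|\ge\delta^pp^{|J|}$, then
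\[
|\ell G|\ge(\delta/2)^{2p}(\ell/2)^{m-o(p)}p^{|J|}.
\]
\end{lemma}
\begin{proof}
Order $J$, and view subsets of $G$ as trees of prefixes. Call $a\in\{1,\dots,p\}^J$ a \emph{profile} of $G$ if $G$ has a nonempty subset whose tree branches exactly $a_x$ ways at every node where coordinate $x$ is chosen.

There are at least $|G|$ profiles. Indeed, delete the last coordinate, and let $G_j$ be the set of shortened vectors that have at least $j$ extensions in $G$. Then $\sum_j|G_j|=|G|$, and appending $j$ to a profile of $G_j$ gives a profile of $G$. The claim follows by induction on $|J|$.

The sum of $\prod_x(p/a_x)^{1/2}$ over all $a\in\{1,\dots,p\}^J$ is at most $(2p)^{|J|}$. Hence some profile satisfies $\prod_xa_x\ge(\delta/2)^{2p}p^{|J|}$. For this profile, only $O(p/\log p)$ entries equal $1$.

Now add $\ell$ trees with this profile, one coordinate at a time. At each stage, fix one representation of the part of the sum already chosen. This gives
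\[
|\ell G|\ge\prod_{x\in J}\min\bigl\{|A_1+\dots+A_\ell|:\ A_i\subseteq\Gamma_x,\ |A_i|=a_x\bigr\}.
\]
Every factor is at least $a_x$. Suppose that $x$ is one of the $m$ given indices and that $a_x\ge2$. If $A_1+\dots+A_\ell$ has trivial stabilizer, Kneser's theorem \cite[Theorem 5.5]{TV} shows that its size is at least $\ell(a_x-1)+1\ge\ell a_x/2$. Otherwise it is a union of parallel lines. Since it contains a translate of $A_1$, there are at least $a_x\ell/p$ of these lines, and its size is at least $\ell a_x$.
\end{proof}

\section{Proofs}

\subsection{Proof of the Hal\'asz-type inequality}
Fix $\alpha\in(0,1/2]$ and $s=\lceil3/\alpha\rceil$, and put $r=\lceil p/\sqrt{\log p}\,\rceil$. Thus $r=o(p)$, while $p^{-r}$ is smaller than any fixed exponential. We begin by describing the polynomial phases that can have a non-negligible average.

\begin{lemma}\label{lem:phases}
Let $\alpha p\le t\le p$, $1\le k\le s+1$ and $|B|\le t/4$. Let $H$ be a function of $X_B$ with $|H|\le1$, let $D\in\cD_k(\cP_t)$, and suppose that
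\[
\Bigl|\E_{X\in\cP_t}H(X_B)D(X)\,e\Bigl(\sum_{x\notin B}\sum_{j=k}^sc_{x,j}X_x^j\Bigr)\Bigr|\ge\delta^p.
\]
Then one can define $c_{x,j}$ for $x\in B$, and choose a nonzero polynomial $g$ of degree $O(r)$ and an integer $t'=t-O(r)$, so that the following hold for $k\le j\le s$:
\begin{enumerate}
\item[(a)] $\sum_xc_{x,j}g(x)F(x)=0$ for all polynomials $F$ with $\deg F\le jt-O(r)$;
\item[(b)] $\sum_xc_{x,j}X_x^j$ is constant on each coset of $g\cP_{t'}$ in $\cP_t$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (b) follows from (a), since $(P+gP')^j-P^j=gF$ with $\deg F\le\deg P'+(j-1)t$. We prove (a) by downward induction on $j$. We start with $g=1$ and replace $g$ by a multiple at each step, which preserves the earlier identities at the cost of larger implied constants.

Suppose that all degrees above $j$ have been handled, and put $C=g\cP_{t'}$. Add the terms $c_{x,l}X_x^l$ with $x\in B$ and $l>j$ to the phase, and modify $H$ to compensate. By (b), the terms of degree above $j$ now have constant sum on each coset of $C$. Choose a coset on which the average has modulus at least $\delta^p$, and translate it to $C$. The function $D$ and the terms of degree below $j$ combine into an element of $\cD_j(C)$. Therefore
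\[
\Bigl\|H'(X_B)\,e\Bigl(\sum_{x\notin B}c_{x,j}X_x^j\Bigr)\Bigr\|_{U^j(C)}\ge\delta^p
\]
for some $H'$ with $|H'|\le1$.

Put $\lambda(F)=\sum_{x\notin B}c_{x,j}F(x)$. Differentiate the last function in the directions $gP_2,\dots,gP_j\in C$. The result is a function of $X_B$ times $e(j!\,\lambda(Xg^{j-1}P_2\cdots P_j))$. Its mean over $C$ is zero unless this linear phase is trivial on the elements of $C$ that vanish on $B$. So, with probability at least $\delta^{2^jp}$ over $P_2,\dots,P_j\in\cP_{t'}$,
\begin{equation}\label{eq:hankel}
\lambda(g^j\pi_BP_1P_2\cdots P_j)=0\quad\text{for all }P_1\in\cP_{t'-|B|}.
\end{equation}
When all but one of $P_2,\dots,P_j$ are fixed, \eqref{eq:hankel} defines a subspace. Consequently, its probability does not decrease if we restrict each $P_l$ to a subspace. We restrict $P_l$ to $x^{a_l}\cP_r$, where $0\le a_l\le t'-r$. As $sp^{-r}<\delta^{2^jp}$, there is a solution in which every $P_l$ is nonzero. Hence, for each $0\le a\le(j-1)(t'-r)$, there is a nonzero $g_a$ of degree less than $sr$ such that $\lambda$ vanishes on $g^j\pi_Bx^ag_a\cP_{t'-|B|}$. (For $j=1$, take $g_0=1$.)

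Choose $O(1)$ values of $a$, including both endpoints, with gaps at most $t/2$. Let $\tilde g$ be $g^j$ times the product of the corresponding $g_a$. For each chosen $a$, the functional $\lambda$ vanishes on $\tilde g\pi_Bx^a\cP_{t'-|B|-O(r)}$, and $t'-|B|-O(r)>t/2$. These ranges of degrees overlap. Thus $\lambda(\tilde gF)=0$ for all multiples $F$ of $\pi_B$ of degree at most $jt-O(r)$.

It follows that there are $c'_x$ with $\lambda(\tilde gF)=\sum_{x\in B}c'_xF(x)$ for all $F$ of degree at most $jt-O(r)$. For $x\in B$, set $c_{x,j}=-c'_x/\tilde g(x)$ if $\tilde g(x)\ne0$, and $c_{x,j}=0$ otherwise. Applying the last identity to $\tilde gF$ gives (a), with $\tilde g^2$ in place of $g$.
\end{proof}

We turn to obstacle (i). The following definition records what we need to know about the spectra of derivatives.

\begin{definition}
A function $w\colon\F_p^2\to[0,1]$ is \emph{admissible} if its Fourier coefficients are nonnegative and $\sum_\xi w(y,\xi)\le1$ for every $y$.
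\end{definition}

If $|u|\le1$, then $w(y,\xi)=|\widehat{\Delta_yu}(\xi)|^2$ is admissible. This follows from Parseval's formula and the identity
\[
w(y,\xi)=\E_{z,a}\Delta_z\Delta_yu(a)\,e(-\xi z)=\frac1p\sum_{z,\zeta}w(z,\zeta)\,e(\zeta y-\xi z).
\]
Admissibility is preserved by averaging and by multiplying $\xi$ by a nonzero scalar.

\begin{lemma}\label{lem:lines}
For all $\beta,\gamma,\delta>0$ there is $\eta>0$ with the following property. Let $C,C'$ be Reed--Solomon codes on $I$, both of dimension at most $|I|-\gamma p$, with $\dim C\ge\gamma p$. Let $w_x$ be admissible for $x\in I$, and suppose that
\begin{equation}\label{eq:heavy}
\E_{Y\in C}\sum_{\xi\in C'}\prod_{x\in I}w_x(Y_x,\xi_x)\ge\delta^p.
\end{equation}
Then there are $I'\subseteq I$ with $|I\setminus I'|\le\beta p$ and $c\in\F_p^{I'}$ such that
\[
\E_y\,w_x(y,c_xy)\ge\eta\ \text{ for all }x\in I',\qquad\Pr_{Y\in C}\bigl[(c_xY_x)_{x\in I'}\in C'|_{I'}\bigr]\ge\eta^p.
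\]
\end{lemma}
\begin{proof}
We may assume that $\beta\le\gamma$. Put $n_0=\dim C$ and $m=\lceil\beta p/4\rceil$, and choose a constant $\eta_1>0$ with $2^{p+1}\eta_1^m\le\delta^p/2$. Call a subset of $\F_p^2$ a \emph{graph} if it meets each vertical line at most once.

\emph{Step 1: decomposing the level sets.} This step follows Gowers \cite{Gow}. The set $\{w_x\ge\eta_1\}$ has at most $1/\eta_1$ points on each vertical line. So any subset of it of size at least $\eta_1p$ contains a graph $A$ with $|A|\ge\eta_1^2p$. Write $w_x=\sum_\chi b_\chi\chi$ as a combination of characters. Admissibility gives $0\le b_\chi\le1/p$ and $\sum_\chi b_\chi\le1$. By H\"older's inequality,
\[
\eta_1|A|\le\sum_\chi b_\chi\Bigl|\sum_{a\in A}\chi(a)\Bigr|\le\Bigl(\frac1p\sum_\chi\Bigl|\sum_{a\in A}\chi(a)\Bigr|^4\Bigr)^{1/4}=(pM)^{1/4},
\]
where $M$ is the number of solutions of $a_1+a_2=a_3+a_4$ in $A$. Thus $M\ge\eta_1^6|A|^3$. The Balog--Szemer\'edi--Gowers theorem \cite[Section 2.5]{TV} now gives $\Gamma\subseteq A$ with $|\Gamma|=\Omega(p)$ and $|\Gamma+\Gamma|=O(p)$. By repeating this, we partition $\{w_x\ge\eta_1\}$ into $O(1)$ such graphs, which we call \emph{pieces}, and a remainder of size at most $\eta_1p$.

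\emph{Step 2: choosing one piece in most coordinates.} Fix a set $E$ of $m$ coordinates. By Lemma~\ref{lem:odl}, the terms of \eqref{eq:heavy} with $w_x(Y_x,\xi_x)<\eta_1$ for all $x\in E$ contribute at most $\eta_1^m$. The terms with $(Y_x,\xi_x)$ in the remainder for all $x\in E$ also contribute at most $\eta_1^m$, because $Y_E$ is uniform and the inner sum is at most $1$.

Discard these terms for all $E$, and apply the pigeonhole principle to the rest. We obtain a set $I_1$ with $|I\setminus I_1|\le\beta p/2$, a piece $\Gamma_x$ for each $x\in I_1$, and a constant $\delta_1>0$ such that
\[
G=\bigl\{(Y_x,\xi_x)_{x\in I_1}:Y\in C,\ \xi\in C'\bigr\}\cap\prod_{x\in I_1}\Gamma_x
\]
has size at least $\delta_1^pp^{n_0}$.

\emph{Step 3: replication.} Let $\ell$ be a large constant. By Pl\"unnecke's inequality \cite[Section 6.5]{TV}, $|(\ell+1)\Gamma_x|=O_\ell(p)$. If $V$ is the intersection of $\ell\Gamma_x$ with a vertical line, then $|V||\Gamma_x|=|V+\Gamma_x|$, so $|V|=O_\ell(1)$. Every element of $\ell G$ is again a pair of restricted codewords. Once its first codeword is fixed, Lemma~\ref{lem:list} leaves $e^{o(p)}$ choices for the second. Hence
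\[
|\ell G|\le e^{o(p)}p^{n_0}.
\]
Let $I'$ be the set of $x\in I_1$ for which some line $L_x$ contains more than $p/\ell$ points of $\Gamma_x$. Suppose that $|I_1\setminus I'|\ge\beta p/2$. Choose $J\subseteq I_1$ of size $n_0$ containing at least $\beta p/2$ elements outside $I'$. The pieces are graphs, so $G$ projects injectively to the coordinates in $J$. Lemma~\ref{lem:replication} gives
\[
|\ell G|\ge(\delta_1/2)^{2p}(\ell/2)^{\beta p/2-o(p)}p^{n_0}.
\]
Since $\delta_1$ does not depend on $\ell$, this is a contradiction for large $\ell$. Fixing such an $\ell$, we have $|I\setminus I'|\le\beta p$.

\emph{Step 4: the slopes.} For $x\in I'$, the line $L_x$ is not vertical. Let $c_x$ be its slope. As $w_x$ has nonnegative Fourier coefficients, its mean on the parallel line through the origin is at least its mean on $L_x$. So $\E_yw_x(y,c_xy)\ge\eta_1/\ell$.

The number of lines of slope $c_x$ that meet $\Gamma_x$ is at most $|\Gamma_x+\Gamma_x|/(p/\ell)=O(1)$. By the pigeonhole principle, there are $b\in\F_p^{I'}$ and a constant $\delta_2>0$ such that $(c_xY_x+b_x)_{x\in I'}\in C'|_{I'}$ for at least a $\delta_2^p$ fraction of $Y\in C$. The homogeneous system, with $b=0$, has as many solutions.
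\end{proof}

Next, we apply this lemma to each direction of differentiation in turn.

\begin{proposition}\label{prop:top}
For all $k\ge1$ and $\beta,\gamma,\delta>0$ there is $\eta>0$ with the following property. Let $C$ be a Reed--Solomon code on $I$ with $\gamma p\le\dim C\le|I|-\gamma p$. Let $|u_x|\le1$ for $x\in I$, and suppose that
\begin{equation}\label{eq:relation}
\E_{Y\in C^{k-1}}\sum_{\xi\in C^\perp}\prod_{x\in I}\bigl|\widehat{\Delta_{Y_x}u_x}(\xi_x)\bigr|^2\ge\delta^p,
\end{equation}
where $Y_x\in\F_p^{k-1}$ lists the $x$-coordinates of the $k-1$ codewords. Then $\max_c\|u_x(y)e(-cy^k)\|_{U^k}\ge\eta$ for all but $\beta p$ indices $x\in I$.
\end{proposition}
\begin{proof}
For $1\le j\le k$, $y\in\F_p^{k-j}$ and $c\in\F_p$, define
\[
W_{x,j}(y;c)=\E_{z\in(\F_p^*)^{j-1}}\bigl|\widehat{\Delta_{y,z}u_x}(cz_1\cdots z_{j-1})\bigr|^2.
\]
Its sum over $c$ is at most $1$. For $j<k$, it is admissible as a function of $c$ and the last entry of $y$, and
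\begin{equation}\label{eq:W}
W_{x,j+1}(y';c)=\E_{y\ne0}W_{x,j}(y',y;cy).
\end{equation}
Put $\beta'=\min(\beta,\gamma)/(4k)$. We show by induction on $j$ that there are a set $I_j\subseteq I$ with $|I\setminus I_j|\le2(j-1)\beta'p$, a Reed--Solomon code $C_j$ on $I_j$ of dimension $\dim C^\perp$, and a constant $\delta_j>0$ such that
\begin{equation}\label{eq:induct}
\E_{Y\in C^{k-j}}\sum_{c\in C_j}\prod_{x\in I_j}W_{x,j}(Y_x;c_x)\ge\delta_j^p.
\end{equation}
The case $j=1$ is \eqref{eq:relation}. Note that $C|_{I_j}$ and $C_j$ will always have codimension at least $\gamma p/2$.

Suppose that \eqref{eq:induct} holds for some $j<k$. For at least a $\delta_j^p/2$ fraction of $Y'\in C^{k-j-1}$, the average over the last codeword is at least $\delta_j^p/2$. For each such $Y'$, Lemma~\ref{lem:lines}, with parameters $\beta'$ and $\gamma/2$, gives a set $I'$ and a vector $c(Y')$. By \eqref{eq:W}, we have $W_{x,j+1}(Y'_x;c_x(Y'))=\Omega(1)$ for all $x\in I'$. At the cost of a factor $2^{-p}$, we may assume that $I'$ does not depend on $Y'$.

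For independent random $Y'$ and $Y\in C$, it follows that with probability $e^{-O(p)}$ the vector $c(Y')$ is defined and $(c_x(Y')Y_x)_{x\in I'}\in C_j|_{I'}$. The probability that $Y$ has more than $\beta'p$ zero coordinates is at most $2^pp^{-\beta'p}$, which is negligible in comparison. So we can fix $Y$ with at most $\beta'p$ zeros for which this event holds for an $e^{-O(p)}$ fraction of $Y'$. Now \eqref{eq:induct} holds for $j+1$ with
\[
I_{j+1}=\{x\in I':Y_x\ne0\},\qquad C_{j+1}=\{(\xi_x/Y_x)_{x\in I_{j+1}}:\xi\in C_j\}.
\]

Finally, take $j=k$. By Lemma~\ref{lem:odl}, we have $\max_cW_{x,k}(c)=\Omega(1)$ for all but $\beta'p$ indices $x\in I_k$. This suffices, because
\[
\bigl\|u_x(y)e(-cy^k/k!)\bigr\|_{U^k}^{2^k}=\E_{z\in\F_p^{k-1}}\bigl|\widehat{\Delta_zu_x}(cz_1\cdots z_{k-1})\bigr|^2\ge\tfrac12W_{x,k}(c).\qedhere
\]
\end{proof}

For the rest of this subsection, let $t=\lceil\alpha p\rceil$. It is enough to prove Theorem~\ref{thm:ineq} for this value, since a larger $\cP_t$ is a union of cosets of $\cP_{\lceil\alpha p\rceil}$.

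\begin{proposition}\label{prop:lower}
For all $1\le k\le s$ and $\beta,\delta>0$ there is $\eta>0$ with the following property. Let $|B|\le t/4$, let $|h_x|\le1$ for $x\in B$, and let $h_x\in\cA_{k+1}$ for $x\notin B$. If $|T(h)|\ge\delta^p$, then $\|h_x\|_{(k)}\ge\eta$ for all but $\beta p$ indices $x\in B$.
\end{proposition}
\begin{proof}
For $x\notin B$, write $h_x=e(Q_x)D_x$ with $D_x\in\cD_{k+1}$. After absorbing terms of low degree into $D_x$, we may assume that $Q_x$ contains only monomials of degree at least $k+1$. Lemma~\ref{lem:phases}, with $k+1$ in place of $k$, gives polynomials $Q_x$ for $x\in B$ such that $\sum_xQ_x(X_x)$ is constant on the cosets of a subcode $g\cP_{t'}$.

Pass to a coset $b+g\cP_{t'}$ on which the average has modulus at least $\delta^p$, and delete the $o(p)$ coordinates at which $g$ vanishes. We are left with a Reed--Solomon code $C$ of dimension $\alpha p-o(p)$ on a set $I$ of size $p-o(p)$. Replacing $B$ by $B\cap I$, we have
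\[
\Bigl|\E_{X\in C}\prod_{x\in B}u_x(X_x)\prod_{x\in I\setminus B}D'_x(X_x)\Bigr|\ge\delta^p,
\]
where $D'_x\in\cD_{k+1}$, and $u_x$ is a translate of $h_xe(-Q_x)$ for $x\in B$.

By convexity, we may take each $D'_x$ to be a single dual function. Let $u_x$ be its factor at $\omega=(0,\dots,0,1)$. Pairing the other factors along the last direction gives $D'_x(a)=\E_z\,u_x(a+z)D_{x,z}(a)$ with $D_{x,z}\in\cD_k$. Therefore
\[
\delta^p\le\E_{Z\in\F_p^{I\setminus B}}\Bigl\|\prod_{x\in B}u_x(X_x)\prod_{x\in I\setminus B}u_x(X_x+Z_x)\Bigr\|_{U^k(C)}.
\]
Raise this to the power $2^k$ and use Jensen's inequality. The vector $(X_B,X_{I\setminus B}+Z)$ is uniform on $\F_p^I$, so
\[
\delta^{2^kp}\le\E_{Y\in C^k}\prod_{x\in I}\E_a\Delta_{Y_x}u_x(a)=\E_{Y\in C^{k-1}}\sum_{\xi\in C^\perp}\prod_{x\in I}\bigl|\widehat{\Delta_{Y_x}u_x}(\xi_x)\bigr|^2.
\]
The equality comes from the identity $\E_a\Delta_yv(a)=\sum_\xi|\widehat v(\xi)|^2e(\xi y)$, applied in the last direction. Proposition~\ref{prop:top} with $\beta/2$, together with \eqref{eq:compare}, completes the proof.
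\end{proof}

\begin{proposition}\label{prop:control}
For all $1\le k\le s+1$ and $\beta,\delta>0$ there is $\eta>0$ with the following property. If $|h_x|\le1$ for all $x$, and $\|h_x\|_{(k)}\le\eta$ for at least $\beta p$ indices $x$, then $|T(h)|\le\delta^p$.
\end{proposition}
\begin{proof}
We may assume that $\beta\le\alpha/10$, and we use downward induction on $k$. The case $k=s+1$ follows from Proposition~\ref{prop:partition} and \eqref{eq:compare}.

Let $k\le s$, and let $\eta'$ be the constant for $k+1$, $\beta$ and $\delta/8$. Let $B_0$ be a set of $\lceil\beta p\rceil$ indices with $\|h_x\|_{(k)}\le\eta$. For $x\notin B_0$, use Lemma~\ref{lem:reg} to write $h_x=h'_x+h''_x$ with $\|h''_x\|_{(k+1)}\le\eta'$. Note that $|h''_x|\le2$. Expand $T(h)$ into at most $2^p$ terms, indexed by the set $E$ of coordinates at which $h''_x$ is chosen.

If $|E|\ge\beta p$, the induction hypothesis bounds the term by $2^p(\delta/8)^p$. If $|E|<\beta p$, expand the functions $h'_x$ as well. The term is then at most $(2K^2)^p$ times an average of the kind treated in Proposition~\ref{prop:lower}, with $B=B_0\cup E$. That proposition, with $\beta/2$, bounds this average by $(\delta/8K^2)^p$ if $\eta$ is small enough. So every term is at most $(\delta/4)^p$.
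\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ineq}]
Assume that $\eps\le1$, and put $\mu_x=\|h_x\|_{[s]}$. Choose $\beta\le\alpha/4$ small in terms of $\eps$. Let $\eta\le\eps/4$ be given by Proposition~\ref{prop:control} for $k=1$ and $\delta=\eps/8$. By Lemma~\ref{lem:reg}, we can write $h_x=h'_x+h''_x$ with $\|h''_x\|_{[s]}\le\eta$ and
\[
h'_x=\sum_{Q\in\Xi_x}\lambda_{x,Q}\,e(Q),\qquad\Xi_x\subseteq\cQ_s,\quad|\Xi_x|\le K,\quad|\lambda_{x,Q}|\le K^2.
\]
By \eqref{eq:weil}, $|\lambda_{x,Q}|\le|\widehat{h'_x}(Q)|+o(1)\le\mu_x+\eps/2$.

Expand $T(h)$ according to the set $E$ of coordinates at which $h''_x$ is chosen. The sets with $|E|\ge\beta p$ contribute at most $(\eps/2)^p$ in total. A set with $|E|<\beta p$ contributes at most
\[
2^{|E|}\prod_{x\notin E}(\mu_x+\eps/2)\sum_{(Q_x)\in\prod_{x\notin E}\Xi_x}\Bigl|\E_{X\in\cP_t}H_E(X_E)\,e\Bigl(\sum_{x\notin E}Q_x(X_x)\Bigr)\Bigr|,
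\]
where $|H_E|\le1$. Summed over all $E$, the tuples whose average is below $(\eps/16K)^p$ contribute at most $(\eps/2)^p$.

For any other tuple, we apply Lemma~\ref{lem:phases} with $k=1$ and $B=E$. Let $c_{x,j}$ be the coefficient of $y^j$ in $Q_x$. By (a), the vector $(c_{x,j}g(x))_x$ is orthogonal to $\cP_{\lceil t/2\rceil}$, so it is given by a polynomial of degree less than $p-t/2$. Apply Lemma~\ref{lem:list} on $I=\F_p\setminus E$, once for each $j$. We find that there are only $e^{o(p)}$ such tuples for each $E$.

Since $\mu_x+\eps/2\le(1-\eps/4)(\mu_x+\eps)$, we conclude that
\[
|T(h)|\le2(\eps/2)^p+e^{o(p)}\binom p{\lfloor\beta p\rfloor}(4/\eps)^{\beta p}(1-\eps/4)^p\prod_x(\mu_x+\eps).
\]
For small enough $\beta$, both terms are $o\bigl(\prod_x(\mu_x+\eps)\bigr)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
We may assume that $\alpha\le1/4$, and we keep $s=\lceil3/\alpha\rceil$. Put $\kappa=\lfloor(p-1)/d\rfloor$, so that $1\le\kappa<s$, and put $\rho=p!/p^p\ge e^{-p}$. Let $f$ be a uniformly random monic polynomial of degree $d$. Its vector of values is uniform on a coset of $\cP_d$. For a function $F$ on $\F_p^{\F_p}$, write $\Lambda(F)=\E\,F(f)$.

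Let $\Pi$ be the indicator function of the permutations. Since $N_d(p)=(p-1)p^d\Lambda(\Pi)$, our goal is to show that
\begin{equation}\label{eq:goal}
\Lambda(\Pi)=\rho\,p^\kappa+O(e^{-cp}\rho).
\end{equation}
We split $\Pi$ into major and minor arcs, in the manner of Eberhard, Manners and Mrazovi\'c \cite{EMM}, with one major arc for each $Q\in\cQ_s$.

For $S\subseteq\F_p$, let $F_S$ be the part of the Fourier expansion of $F$ whose frequencies have support exactly $S$. Put $F^{=m}=\sum_{|S|=m}F_S$ and $F^{\le m}=\sum_{|S|\le m}F_S$. For $h\colon\F_p\to\C$, let $h^\otimes(X)=\prod_xh(X_x)$, and abbreviate $e(Q)^\otimes$ to $e_Q$.

\begin{lemma}\label{lem:level}
Fix $\eps>0$ and let $|h|\le5$. Let $Q\in\cQ_s$, $a=|\widehat h(Q)|$ and $b=\max_{Q'\ne Q}|\widehat h(Q')|$. Then for all $0\le m\le p$,
\[
\bigl|\Lambda\bigl(e_Q\,(\overline{e_Q}\,h^\otimes)^{=m}\bigr)\bigr|\le(a+\eps)^{p-m}(b+\eps)^m.
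\]
\end{lemma}
\begin{proof}
For $w\in\C$, let $h_w=wh+(1-w)\widehat h(Q)e(Q)$. The quantity to be bounded is the coefficient of $w^m$ in the polynomial $\Lambda(h_w^\otimes)$. Take $|w|=R=(a+\eps)/(b+\eps)$, which lies between two positive constants. Then $|h_w|=O(1)$ and $|\widehat{h_w}(Q)|=a$. For $Q'\ne Q$, \eqref{eq:weil} gives
\[
|\widehat{h_w}(Q')|\le Rb+o(1)=a+\eps-R\eps+o(1).
\]
Thus $\|h_w\|_{[s]}\le a+\eps-\Omega(1)$. Applying Theorem~\ref{thm:ineq} to a constant multiple of $h_w$, we get $|\Lambda(h_w^\otimes)|\le(a+\eps)^p$. The lemma follows from Cauchy's estimate.
\end{proof}

\begin{lemma}\label{lem:ld}
Let $\theta(y)$, $y\in\F_p$, be independent complex random variables with $|\theta(y)|\le3$ and $\E\exp\Re(\overline z\theta(y))\le\exp(\sigma|z|^2/4)$ for all $z\in\C$. Let $a\ge b$ be the two largest of the numbers $|\widehat\theta(Q)|$, $Q\in\cQ_s$. Then for any fixed continuous $\varphi\ge0$,
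\[
\E\,\varphi(a,b)^p\le\Bigl(\max_{0\le u,v\le3}\varphi(u,v)e^{-(u^2+v^2)/\sigma}+o(1)\Bigr)^p.
\]
\end{lemma}
\begin{proof}
Fix $Q\ne Q'$ and $\zeta,\zeta'$ of modulus at most $3$. Put $z_y=\frac2\sigma\bigl(\zeta e(Q(y))+\zeta'e(Q'(y))\bigr)$, and apply Markov's inequality to $\exp\Re\sum_y\overline{z_y}\theta(y)$. By \eqref{eq:weil}, the probability that $(\widehat\theta(Q),\widehat\theta(Q'))$ is within $1/p$ of $(\zeta,\zeta')$ is at most $\exp(-p(|\zeta|^2+|\zeta'|^2)/\sigma+o(p))$. Now sum over $Q,Q'$ and over a net of pairs $(\zeta,\zeta')$. There are $p^{O(1)}$ terms.
\end{proof}

\paragraph{The minor arcs.}
Define $M_QF=e_Q(\overline{e_Q}F)^{\le p/10}$. Since $\sum_yQ(y)=0$, we have $\overline{e_Q}\Pi=\Pi$, and so $M_Q\Pi=e_Q\Pi^{\le p/10}$. If the values $\omega(y)$ are independent and uniform on the unit circle, then
\[
\Pi=\E_\omega\Bigl[\prod_y\overline{\omega(y)}\cdot\omega^\otimes\Bigr].
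\]
Fix $\omega$. Let $a\ge b$ be the two largest values of $|\widehat\omega(Q)|$, the first being attained at $Q^*$. Apply Lemma~\ref{lem:level} to $Q^*$ with $m>p/10$, and to each $Q\ne Q^*$ with $m\le p/10$. This gives
\[
\Bigl|\Lambda\Bigl(\omega^\otimes-\sum_QM_Q\omega^\otimes\Bigr)\Bigr|\le p^{O(1)}(a+\eps)^{0.9p}(b+\eps)^{0.1p}.
\]
Lemma~\ref{lem:ld} applies to $\omega$ with $\sigma=1$. We have
\[
\max_{u,v\ge0}u^{0.9}v^{0.1}e^{-u^2-v^2}=\Bigl(\frac{0.9^{0.9}\,0.1^{0.1}}{2e}\Bigr)^{1/2}<\frac1e,
\]
because $0.9^{0.9}\,0.1^{0.1}<0.73<2/e$. Taking $\eps$ small and averaging over $\omega$, we obtain
\begin{equation}\label{eq:minor}
\Lambda(\Pi)=\sum_{Q\in\cQ_s}\Lambda\bigl(e_Q\Pi^{\le p/10}\bigr)+O(e^{-cp}\rho).
\end{equation}

\paragraph{The intermediate levels.}
Let $\alpha p/4<m\le p/10$ and $|S|=m$. The conditional expectation of $\Pi$ given $X_S$ is $\rho\tau_m$ times the indicator that $X_S$ has distinct entries, where
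\[
\tau_m=\frac{p^m}{p(p-1)\cdots(p-m+1)}\le(10/9)^m.
\]
Let the $\theta(y)$ be independent copies of $2e^{i\vartheta}$, where $\vartheta$ has density $(1+\cos\vartheta)/2\pi$ on $[0,2\pi]$. Then $\E\,\theta(y)=1$ and $\E\,\theta(y)^j=0$ for $j\ge2$. Hence the indicator above equals $\E_\theta\prod_{x\in S}\theta(X_x)$. With $\phi=\theta-\widehat\theta(0)$, it follows that
\[
\Pi^{=m}=\rho\tau_m\,\E_\theta\bigl((1+\phi)^\otimes\bigr)^{=m}.
\]
Apply Lemma~\ref{lem:level} to $h=(1+\phi)e(Q)$. Here $a=1$, and $b\le\|\theta-1\|_{[s]}+o(1)$ by \eqref{eq:weil}.

The variable $\Re(\overline z(\theta(y)-1))$ has mean zero and lies in an interval of length $4|z|$. By Hoeffding's lemma, Lemma~\ref{lem:ld} applies to $\theta-1$ with $\sigma=8$. Taking $\varphi(u,v)=u^{1/10}$ shows that the $L^{p/10}$ norm of $b$ is at most $\sqrt{0.4/e}+o(1)<0.39$. The same bound holds for its $L^m$ norm. So for small $\eps$,
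\begin{equation}\label{eq:middle}
|\Lambda(e_Q\Pi^{=m})|\le\rho\,(10/9)^m(1+\eps)^p(0.39+\eps)^m\le\rho\,(1+\eps)^p2^{-m}\le e^{-cp}\rho.
\end{equation}

\paragraph{The low levels.}
It remains to evaluate $\Lambda(e_Q\Pi_S)$ for $|S|\le\alpha p/4$. Note that $\Pi_S$ is a function of $X_S$ with $|\Pi_S|\le2^{|S|}$.

First, let $Q\in\cQ_\kappa$. Since $d\nmid p-1$, the polynomial $Q(f)$ has degree less than $p-1$, so $e_Q(f)=1$. The values of $f$ on $S$ are independent and uniform. Hence $\Lambda(e_Q\Pi_S)$ equals $\rho$ if $S=\emptyset$, and $0$ otherwise. These $p^\kappa$ polynomials give the main term in \eqref{eq:goal}.

Now let $Q$ have degree $j>\kappa$ and leading coefficient $q_j$, and put $u=jd-(p-1)\ge1$. We distinguish two cases.

Suppose that $u\le d/2$. Choose a monic polynomial $g$ of degree $d-u$ that vanishes on $S$. For $z\in\F_p$, the difference $Q(f+zg)-Q(f)$ equals $zjq_jf^{j-1}g$ plus terms of degree less than $p-1$. As $f^{j-1}g$ is monic of degree $p-1$, we get $e_Q(f+zg)=e_Q(f)e(-zjq_j)$. The substitution $f\mapsto f+zg$ preserves the law of $f$ and its values on $S$. Averaging over $z$ gives $\Lambda(e_Q\Pi_S)=0$.

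Suppose instead that $u>d/2$. We claim that $|\Lambda(e_Q\Pi_S)|\le2^p12^{-p}$. If not, write $f=x^d+X$ and apply Lemma~\ref{lem:phases} with $t=d$, $k=1$ and $B=S$. We have $c_{x,j}=q_j$ for $x\notin S$, and $jd-O(r)\ge p-1$. So in (a) we may take $F=\pi_Sx^a$, with $a$ chosen to make $\deg(gF)=p-1$. This gives $0=q_j\sum_xg(x)F(x)$, whereas the right side is nonzero.

Summing over $S$ and $Q$, the polynomials of degree greater than $\kappa$ contribute at most $p^s3^{-p}=O(e^{-cp}\rho)$ at the low levels. Together with \eqref{eq:minor} and \eqref{eq:middle}, this proves \eqref{eq:goal}.\qed

\appendix
\section{Proof of Lemma~\ref{lem:list}}\label{app}
The interpolation below is that of \cite{BCPZZ}, and the count of solutions follows Kopparty \cite{Kop}. The only change is that we carry a denominator along.

Let $n=|I|$. We may assume that $n\ge\gamma p$, since otherwise $G=0$. The rational function $R=G/g$ determines $c$ outside at most $r$ zeros of $g$, and $\sum_{i\le r}\binom piK^i=e^{o(p)}$. So it is enough to show that only $p^{O(1)}$ functions $R$ occur. Write $R^{[j]}$ for the $j$th Hasse derivative of $R$.

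\paragraph{Interpolation.}
Choose a large constant $k$, and then a much larger constant $m$. Put
\[
L=1+\tfrac12+\dots+\tfrac1k,\qquad W=(1+\gamma/4)\,m(k+1)/L.
\]
Let $N(W)$ count the $b\in\mathbb Z_{\ge0}^k$ with $\sum_jjb_j\le W$. As $m\to\infty$, comparison with a simplex shows that $N(W)\sim W^k/(k!)^2$, and that the mean of $\sum_jb_j$ over these vectors is asymptotic to $WL/(k+1)=(1+\gamma/4)m$. By Markov's inequality, at least a $\gamma/7$ fraction of them have $\sum_jb_j\le(1+\gamma/2)m$.

We look for a nonzero polynomial $\Phi(X,Y_0,\dots,Y_k)$ in the span of the monomials $X^aY_0^{b_0}Y_1^{b_1}\cdots Y_k^{b_k}$, where $(b_1,\dots,b_k)$ is one of the latter vectors, $a<\gamma mn/8$ and $b_0<\gamma m/8$. There are $\Omega_\gamma(m^2nN(W))$ such monomials. For each $x\in I$ and $y\in\Xi_x$, we require that
\begin{equation}\label{eq:local}
\Phi\Bigl(x+T,\ y-\sum_{j=1}^k(-T)^jY_j+T^{k+1}Z,\ Y_1,\dots,Y_k\Bigr)\equiv0\pmod{T^m}.
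\end{equation}
A monomial $T^iZ^lY_1^{c_1}\cdots Y_k^{c_k}$ with $i<m$ can occur on the left only if $l<m/(k+1)$ and $\sum_jjc_j\le W+m$. So \eqref{eq:local} imposes $O(m^2N(W+m)/k)$ linear conditions. For large $m$,
\[
N(W+m)/N(W)\le2(1+m/W)^k\le2(ek)^{1/(1+\gamma/4)}.
\]
The exponent is less than $1$. Hence, if $k$ is large in terms of $K$ and $\gamma$, there are fewer conditions than monomials, and $\Phi$ exists.

Let $R=G/g$ be as in the lemma. If $x\in I$ and $g(x)\ne0$, then Taylor expansion about $x+T$ gives
\[
c_x=R(x)\equiv\sum_{j=0}^k(-T)^jR^{[j]}(x+T)\pmod{T^{k+1}}.
\]
By \eqref{eq:local}, the rational function $\Phi(X,R,R^{[1]},\dots,R^{[k]})$ vanishes to order $m$ at $x$. There are at least $n-r$ such points.

On the other hand, each $g^{k+1}R^{[j]}$ is a polynomial of degree at most $(1-\gamma)n+o(p)$, and $\Phi$ has total degree at most $(1+5\gamma/8)m$ in the $Y_j$. After clearing denominators, we therefore obtain a polynomial of degree at most
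\[
\gamma mn/8+(1+5\gamma/8)(1-\gamma)mn+o(p)<m(n-r).
\]
It follows that $\Phi(X,R,\dots,R^{[k]})=0$ identically.

\paragraph{Counting the solutions.}
Differentiate $\Phi$ repeatedly, each time with respect to the highest $Y_j$ that occurs. The degrees in the $Y_j$ are less than $p$, so this process ends with a nonzero polynomial in $X$ alone. Thus, for each $R$, one of the $O(1)$ polynomials $\Psi(X,Y_0,\dots,Y_j)$ in this sequence vanishes on $(X,R,\dots,R^{[j]})$ while $\partial\Psi/\partial Y_j$ does not.

Evaluated on $R$, this partial derivative is a nonzero rational function of degree $O(p)$. So there is $z\in\F_{p^2}$ with $g(z)\ne0$ at which it takes a nonzero value $\sigma$. Write $R(z+T)=\sum_iu_iT^i$. For $i\ge1$, the coefficient of $T^i$ in the equation $\Psi=0$ is $\sigma\binom{i+j}ju_{i+j}$ plus a polynomial in $u_0,\dots,u_{i+j-1}$. The binomial coefficient is nonzero when $i+j<p$. Hence $\Psi$, $z$ and $u_0,\dots,u_j$ determine $u_0,\dots,u_{p-1}$.

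These coefficients determine $R$, because for two candidates $G/g$ and $G'/g'$ the polynomial $Gg'-G'g$ has degree less than $p$. There are $O(p^{2k+4})$ choices for $\Psi$, $z$ and $u_0,\dots,u_j$, which completes the proof.\qed

\end{document}
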